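# Motivic decompositions and motivic rigidity in inner type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the motivic rigidity conjecture for all generalized Severi–Brauer varieties, with finite-field coefficients and also with integral coefficients. More generally, we determine the complete mod $p$ motivic decomposition of every projective homogeneous variety under a semisimple group of inner type A. Each multiplicity is the rank of an explicit linear map that depends only on Schur indices. We also compute the canonical $p$-dimension of all these varieties, and characterize the field extensions that preserve their decompositions.

## 1. Introduction

Let $F$ be any field and $p$ a prime. Motives and Chow groups $\operatorname{Ch}$ have coefficients in $\mathbb F_p$ unless stated otherwise. We write $U(X)$ for the upper motive of $X$, and $\operatorname{ind}_p$ for the $p$-part of the Schur index. For a central simple algebra $A$, let $\operatorname{SB}_k(A)$ be the variety of right ideals of reduced dimension $k$.

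### Previous results

If $\operatorname{ind}_pA=p^n$, Karpenko [K13] proved that the motive of every flag variety of $A$ is a sum of shifts of the motives
$$U_l=U(\operatorname{SB}_{p^l}(A)),\qquad 0\le l\le n.$$
He left open the determination of the shifts and multiplicities. Zhykhovich [Z] determined those of $U_0$.

The *rigidity conjecture* ([DC, Conjecture 1], [Z, Conjecture 1.1]) concerns a division algebra $D$ that remains division over an extension $E/F$. It asserts that the complete motivic decomposition of $\operatorname{SB}_k(D)$, with coefficients in a finite field, remains complete over $E$.

The best previous result I know is De Clercq's [DC, Theorem 4.9]: the conjecture holds if $k$ is squarefree, or is four times an odd squarefree number. Its proof uses varieties of *type 0*, whose motive consists of the upper motive and shifts of $U_0$. Both [DC] and [Z] ask whether $\operatorname{SB}_{p^m}(D)$ is always of type 0 when $D$ is $p$-primary.

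### New results

**Theorem A.** *Let $A$ be a central simple $F$-algebra and $E/F$ an extension with $\operatorname{ind}A_E=\operatorname{ind}A$. Let $X$ be any finite product of flag varieties of $A$. With coefficients in a finite field or in $\mathbb Z$, every indecomposable summand of $M(X)$ remains indecomposable over $E$. In particular, the rigidity conjecture holds.*

For a set $I$ of $e$ nonnegative integers, put $\|I\|=\sum_{a\in I}a-\binom e2$.

**Theorem B.** *Let $\operatorname{ind}_pA=p^n$ and $0\le l\le n$. A shift of $U_l$ occurs in $M(\operatorname{SB}_k(A))$ only if $p^l\mid k$ and the shift is divisible by $p^{2l}$. If $p^l\mid k$, the multiplicity of $U_l(p^{2l}j)$ is the rank over $\mathbb F_p$ of the matrix*
$$\left(\ \det\Big[\tbinom ab\Big]_{a\in I,\ b\in J}\ \right)_{I,J}.$$
*Here $I$ and $J$ run over the $(k/p^l)$-element subsets of $\{0,\dots,p^{-l}\deg A-1\}$ with $\|I\|=j+p^{n-l}-1$ and $\|J\|=j$.*

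**Corollary C.** *Let $D$ be a division algebra of degree $p^n$, and let $0\le m<n$. For $0\le l<m$, some shift of $U_l$ occurs in $M(\operatorname{SB}_{p^m}(D))$ if and only if $p^{m-l}>2$. Hence $\operatorname{SB}_{p^m}(D)$ is of type 0 exactly when $m\le1$ or $p^m=4$.*

So the type 0 question has a negative answer in every nontrivial case left open in [DC]. These results follow from Theorems 1–3 below, which cover all semisimple groups of inner type A.

### Method and credit

We study cycles over the function field of a product of generalized Severi–Brauer varieties, modulo numerical equivalence. There, a twisted flag variety has the Chow ring of a smaller split flag variety, and the relevant $F$-rational classes can be computed exactly.

Several ingredients adapt earlier ideas. Discarding anisotropic summands is the principle behind isotropic motives [V] and the Tate traces of De Clercq and Quéguiner-Mathieu (see [DT]). The pairing in Lemma 10 extends that of [Z, Theorem 3.4]. The map $\rho$ below is analogous to the coaction of Petrov and Semenov [PS]. The use of minimal bases and leading terms in K-theory follows Karpenko and Merkurjev [KM].

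## 2. The general theorems

Fix central simple $F$-algebras $A_1,\dots,A_r$. Let $V$ be a finitely generated right $A_i$-module of reduced dimension $k_1+\dots+k_s$. Write $\operatorname{Fl}(k_1,\dots,k_s;V)$ for the variety of flags of submodules
$$0=V_0\subset V_1\subset\dots\subset V_s=V,\qquad \operatorname{rdim}(V_j/V_{j-1})=k_j.$$
A *flag product* is a finite product of such varieties, with $i$ allowed to vary. A semisimple group of inner type A has adjoint group $\prod\operatorname{PGL}_1(A_i)$ for suitable $A_i$, so its projective homogeneous varieties are flag products.

### The index data

For $a\in\mathbb Z^r$, let $A^a$ be the Brauer class $\sum a_i[A_i]$. Given a tuple $q=(q_1,\dots,q_r)$ of powers of $p$, put
$$\nu(a)=\operatorname{ind}_p(A^a)\prod_i\frac{q_i}{\gcd(q_i,a_i)}.$$
This is a power of $p$. It depends only on $a$ modulo a large power of $p$, and is unchanged when $a$ is multiplied by an integer prime to $p$.

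Choose $a^{(1)},\dots,a^{(r)}\in\mathbb Z^r$ reducing to a basis of $\mathbb F_p^r$, with $\sum_j\nu(a^{(j)})$ minimal. Put
$$d_j=\nu(a^{(j)}),\qquad \delta_q=\sum_jd_j-\sum_iq_i^2.$$
Minimality gives the exchange property:
$$\text{if } a\equiv\textstyle\sum_k c_ka^{(k)} \pmod p\text{ and } c_j\ne0\text{ in }\mathbb F_p,\text{ then } d_j\mid\nu(a).\tag{1}$$

Let $R\subset\mathbb F_p[x_1,\dots,x_r]$ be the subring generated by all $(a\cdot x)^{\nu(a)}$. By (1),
$$R=\mathbb F_p[y_1^{d_1},\dots,y_r^{d_r}],\qquad y_j=a^{(j)}\cdot x.$$
Put $h_i=x_i^{q_i^2}$ and $S=\mathbb F_p[h_1,\dots,h_r]$, graded by $\deg x_i=1$.

Call $q$ **admissible** if $R\subset S$. Equivalently, $q_i^2\mid\nu(a)$ whenever $p\nmid a_i$. Taking $a$ to be a unit vector shows that then $q_i\mid\operatorname{ind}A_i$. For admissible $q$ set
$$Y_q=\prod_i\operatorname{SB}_{q_i}(A_i),\qquad U_q=U(Y_q),\qquad H=S/(y_1^{d_1},\dots,y_r^{d_r}).$$
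The $y_j^{d_j}$ form a homogeneous system of parameters of $S$. Thus $S$ is graded free over $R$, and $H$ has Hilbert series $\prod(1-t^{d_j})/\prod(1-t^{q_i^2})$. Its top component $H^{\delta_q}$ is one-dimensional. Let $\tau:H\to H^{\delta_q}\cong\mathbb F_p$ be the projection.

### The operator

Let $q$ be admissible, and let $X=\operatorname{Fl}(k_1,\dots,k_s;V)$ with $V$ an $A_i$-module. If some $k_j$ is not divisible by $q_i$, put $B(X)=0$. Otherwise put $e_j=k_j/q_i$, $e=\sum e_j$, and
$$B(X)=\mathbb F_p[\xi_1,\dots,\xi_e]^{\mathfrak S_{e_1}\times\dots\times\mathfrak S_{e_s}}\big/(\sigma_1,\dots,\sigma_e),\qquad\deg\xi_b=q_i^2,$$
where the $\sigma_k$ are the elementary symmetric polynomials in all the variables. This is the Chow ring of the split flag variety of type $(e_1,\dots,e_s)$, with degrees multiplied by $q_i^2$. For a flag product, $B(X)$ is the tensor product over the factors.

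The substitution $\xi_b\mapsto\xi_b+h_i$, in each factor belonging to $A_i$, defines a ring homomorphism
$$\rho:B(X)\to B(X)\otimes H.$$
Indeed, it sends $1+\sigma_1+\dots+\sigma_e$ to $(1+h_i)^e$. This equals $1$ in $H$, because $e$ is divisible by the $p$-power $n_i=\operatorname{ind}_p(A_i)/q_i$, and $h_i^{n_i}$ is one of the generators $(a\cdot x)^{\nu(a)}$. Define
$$\Theta_q=(1\otimes\tau)\circ\rho:\ B^{j+\delta_q}(X)\to B^j(X).$$

**Theorem 1 (decomposition).** *For every flag product $X$, the complete decomposition of its motive is*
$$M(X)\cong\bigoplus_{q\ \mathrm{admissible}}\ \bigoplus_{j\ge0}U_q(j)^{\oplus\mu_{q,j}},\qquad \mu_{q,j}=\dim_{\mathbb F_p}\Theta_q\big(B^{j+\delta_q}(X)\big).$$
*The motives $U_q(j)$ are pairwise nonisomorphic.*

**Theorem 2 (canonical dimension).** *For a flag product $X$, the tuple $q_i=\operatorname{ind}_p(A_i)_{F(X)}$ is admissible, and $\operatorname{cdim}_pX=\delta_q$.*

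For $r=1$ this recovers Karpenko's incompressibility theorem [K13]. For $q=(1,\dots,1)$ it recovers the formula of [KM] for products of ordinary Severi–Brauer varieties.

**Theorem 3 (rigidity).** *For an extension $E/F$, the following are equivalent.*

*(a) For every flag product $X$, every indecomposable summand of $M(X)$ remains indecomposable over $E$.*

*(b) For every flag product $X$, $\operatorname{cdim}_pX_E=\operatorname{cdim}_pX$.*

*(c) For every $q$ admissible over $F$, the number $\delta_q$ is the same over $E$ and over $F$.*

*These conditions hold if $\operatorname{ind}_p(A^a)_E=\operatorname{ind}_pA^a$ for all $a$. For $r=1$ they are equivalent to $\operatorname{ind}_p(A_1)_E=\operatorname{ind}_pA_1$.*

## 3. Quoted results and the list of indecomposables

Besides standard intersection theory, we use the following results.

**(F1)** Motives of projective homogeneous varieties satisfy Rost nilpotence, integrally and modulo $p$ [CGM]. Modulo $p$ they satisfy Krull–Schmidt, and their indecomposable summands have local endomorphism rings [K13, §2].

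**(F2)** For $G$ of inner type, each indecomposable summand of the motive of a projective $G$-homogeneous variety is a shift of $U(Z)$ for some projective $G$-homogeneous $Z$. Moreover, $U(Z)\cong U(Z')$ if and only if each variety has a closed point of degree prime to $p$ over the function field of the other [K13, Theorem 3.5, Corollary 2.15].

**(F3)** For $X$ projective homogeneous, $\operatorname{cdim}_pX$ is the least dimension of a closed subvariety $Z\subset X$ such that $Z_{F(X)}$ has a zero-cycle of degree prime to $p$. It equals $\dim U(X)$ [K10, Theorem 5.1].

**(F4)** The index reduction formulas [MPW] give, for any Brauer class $A'$,
$$\operatorname{ind}A'_{F(\operatorname{SB}_k(A))}=\gcd_{a\in\mathbb Z}\ \frac{k}{\gcd(k,a)}\operatorname{ind}(A'\otimes A^{\otimes a}).$$
For $A'=A$ this is $\gcd(k,\operatorname{ind}A)$.

**(F5)** Let $C$ be a central division algebra. The motive of $\operatorname{Fl}(k_1,\dots,k_s;C^e)$ is the sum of the motives
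$$M\Big(\prod_{b=1}^e\operatorname{Fl}(k_{1b},\dots,k_{sb};C)\Big)\Big(\sum_{j<j',\ b>b'}k_{jb}k_{j'b'}\Big).$$
Here $(k_{jb})$ runs over the nonnegative integer matrices with row sums $k_j$ and column sums $\deg C$. This is the Białynicki-Birula decomposition for $\mathbb G_m$ acting with distinct weights on the summands of $C^e$ ([K01], [B]).

**(F6)** Let $Z$ be a product of $r$ generalized Severi–Brauer varieties, the $i$-th belonging to a matrix algebra over $A_i$. Over an algebraically closed extension it becomes a product $\bar Z$ of Grassmannians $\operatorname{Gr}(k_i,N_i)$, with tautological bundles $T_i$. The image of $K_0(Z)\to K_0(\bar Z)$ is generated as a group by the classes
$$\operatorname{ind}\big(A^{(|\lambda_1|,\dots,|\lambda_r|)}\big)\cdot\Big[\bigotimes_i\Sigma^{\lambda_i}T_i^\vee\Big].$$
Here $\lambda_i$ runs over the partitions in the $k_i\times(N_i-k_i)$ box, and $\Sigma^\lambda$ is the Schur functor ([LSW], [P]).

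The next lemma indexes the upper motives; compare [DC2].

**Lemma 4.**

1. *A tuple of $p$-powers $q_i\mid\deg A_i$ is admissible if and only if each $A_i$ has index $q_i$ over the function field of $Y_q=\prod\operatorname{SB}_{q_i}(A_i)$.*
2. *For a flag product $Z$, the tuple $q_i=\operatorname{ind}_p(A_i)_{F(Z)}$ is admissible, and $U(Z)\cong U_q$.*
3. *Every indecomposable summand of the motive of a flag product is isomorphic to $U_q(j)$ for a unique admissible $q$ and a unique $j$.*

*Proof.* (1) Iterating (F4), the $p$-part of the index of $A_i$ over the function field of $\prod_{k\ne i}\operatorname{SB}_{q_k}(A_k)$ is $\min_{a_i=1}\nu(a)/q_i$. The index over $F(Y_q)$ is the minimum of this number and $q_i$. By scaling and periodicity of $\nu$, the condition $a_i=1$ may be replaced by $p\nmid a_i$.

(2) There is a finite extension $K/F(Z)$ of degree prime to $p$ over which each $A_i$ has index $q_i$. Thus $Y_q(K)\ne\emptyset$, and $K(Y_q)/K$ is purely transcendental. It follows that $q_i$ divides the index of $A_i$ over $F(Y_q)$, and hence equals it. So $q$ is admissible.

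All reduced dimensions in a factor of $Z$ belonging to $A_i$ are divisible by $q_i$. Therefore $Z$ has an $F(Y_q)$-point, and (F2) gives $U(Z)\cong U_q$.

(3) Existence follows from (2) and (F2), applied to the product of the groups $\operatorname{PGL}_1(\operatorname{End}_{A_i}V)$ over the factors. The shift is determined by the lowest Tate summand over a splitting field. If $U_q\cong U_{q'}$, then (F2) and (1) give $q_i\mid q_i'$ and $q_i'\mid q_i$. ∎

## 4. Leading terms of exponential sums

**Lemma 5.** *Let $g=\sum_an_a\exp(a\cdot x)\in\mathbb Q[[x_1,\dots,x_r]]$ be a finite sum with $n_a\in\nu(a)\mathbb Z$. Suppose that $g$ has no terms of degree less than $d$. Then its degree $d$ part $z$ has integer coefficients, and $z\bmod p$ lies in $R$.*

*Proof.* Each $\exp(a\cdot x)$ is an integral power series in the variables $\exp(x_i)-1$. This change of variables preserves lowest-degree forms. We obtain:

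$(*)$ If a finite sum $\sum c_a\exp(a\cdot x)$ has all $c_a$ in an additive subgroup $\Gamma\subset\mathbb Q$, and has no terms of degree less than $d'$, then its degree $d'$ part has coefficients in $\Gamma$.

In particular, $z$ is integral.

Fix $j$. Choose $v\in\mathbb Z^r$ with $a^{(j)}\cdot v\equiv1$ and $a^{(k)}\cdot v\equiv0\pmod p$ for $k\neq j$. Put $\partial=\sum v_i\,\partial/\partial x_i$. For a power $s$ of $p$ with $1\le s<d_j$, consider the polynomial
$$Q(u)=\frac us\binom{u-2}{s-1}.$$
It has degree $s$ and leading coefficient $1/s!$. We claim that $n_aQ(a\cdot v)\in p\mathbb Z_{(p)}$ for every $a$. Put $u=a\cdot v$.

- If $p\nmid u$, then $d_j\mid n_a$ by (1). Since $sQ(u)\in\mathbb Z$ and $ps\mid d_j$, the claim follows.
- If $p\mid u$ and $s=1$, then $Q(u)=u\in p\mathbb Z$.
- If $p\mid u$ and $s>1$, then $Q(u)=\binom us\frac{u-s}{u-1}\in p\mathbb Z_{(p)}$.

Now $Q(\partial)g=\sum n_aQ(a\cdot v)\exp(a\cdot x)$ has no terms of degree less than $d-s$. Its degree $d-s$ part is $\partial^sz/s!$. By $(*)$, this polynomial vanishes modulo $p$.

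The polynomial $\partial^sz/s!$ is the coefficient of $t^s$ in $z(x+tv)$. Modulo $p$, in the coordinates $y_1,\dots,y_r$, the operator $\partial^s/s!$ therefore sends $y_j^w$ to $\binom ws y_j^{w-s}$ and is linear over the other variables. If $s$ is the $p$-part of $w>0$, then $\binom ws\not\equiv0\pmod p$. Hence every exponent of $y_j$ in $z\bmod p$ is divisible by $d_j$. This holds for every $j$, so $z\bmod p\in R$. ∎

## 5. Numerical Chow rings

In §§5–7, fix an admissible $q$. Write
$$Y=Y_q=\prod Y_i,\qquad L=F(Y),\qquad\delta=\delta_q,\qquad\Theta=\Theta_q.$$
By Lemma 4, $(A_i)_L\cong M_{m_i}(C_i)$ with $C_i$ a division algebra of degree $q_i$.

For a smooth projective $L$-variety $Z$, let $N(Z)$ be the quotient of $\operatorname{Ch}(Z)$ by the radical of the pairing $(\alpha,\beta)\mapsto\deg(\alpha\beta)\in\mathbb F_p$. By the projection formula, products, pullbacks and pushforwards descend to $N$. So does the action of correspondences. If all closed points of $Z$ have degree divisible by $p$, then $N(Z)=0$.

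For an $F$-variety $Z$, write $N(Z)=N(Z_L)$, and let $\operatorname{Rat}(Z)\subset N(Z)$ be the image of $\operatorname{Ch}(Z)$. Its elements are called *rational*.

By Morita equivalence, a factor $\operatorname{Fl}(k_1,\dots,k_s;V)$ belonging to $A_i$ becomes $\operatorname{Fl}(k_1,\dots,k_s;C_i^e)$ over $L$. Let $\mathcal E_1,\dots,\mathcal E_s$ be the successive quotients of its tautological flag of $C_i$-modules. As a vector bundle, $\mathcal E_j$ has rank $q_ik_j$. For any bundle $\mathcal E$ of $C_i$-modules, the reduced trace gives an isomorphism of vector bundles
$$\mathcal Hom_{C_i}(\mathcal E,C_i)\cong\mathcal E^\vee.\tag{2}$$

**Proposition 6.** *For every flag product $X$ there is a graded ring isomorphism $B(X)\cong N(X)$. When these rings are nonzero, it sends the $w$-th elementary symmetric polynomial in the $j$-th block of variables of a factor to $c_{wq_i^2}(\mathcal E_j)$.*

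*Proof.* First take one factor and apply (F5). Suppose some entry satisfies $0<k_{jb}<q_i$. Then the residue field of each closed point of the corresponding variety lowers the index of $C_i$, so has degree divisible by $p$. That summand contributes nothing to $N$.

The remaining matrices have all entries in $\{0,q_i\}$. They exist only if $q_i$ divides all $k_j$, and then there are $e!/\prod e_j!$ of them. They give Tate motives with shifts divisible by $q_i^2$. So $N$ of this factor is concentrated in degrees divisible by $q_i^2$.

Tensoring these decompositions gives $\dim N(X)=\dim B(X)$ for every flag product. We may assume that this dimension is nonzero.

In each factor, the Chern classes of $\mathcal E_j$ of degree not divisible by $q_i^2$ vanish in $N$. The Whitney relation $\prod_jc(\mathcal E_j)=1$ therefore shows that the stated assignment defines a ring homomorphism $B(X)\to N(X)$.

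Its image contains the class of a rational point. To see this on one factor, consider the projection $C_i^e\to C_i^{e-e_1}$. It defines a section of
$$\mathcal Hom_{C_i}(\mathcal E_1,C_i^{e-e_1})\cong(\mathcal E_1^\vee)^{\oplus(e-e_1)}.$$
The zero scheme is $\operatorname{Fl}(k_2,\dots,k_s;C_i^{e-e_1})$, which has the expected codimension. By induction, $\prod_jc_{\rm top}(\mathcal E_j^\vee)^{e_{j+1}+\dots+e_s}$ is the class of a rational point. For a flag product, multiply these classes.

The homomorphism is thus nonzero on the one-dimensional top component of $B(X)$. By Poincaré duality for split flag varieties, every nonzero ideal of $B(X)$ contains that component. So the homomorphism is injective, and it is bijective by the dimension count. ∎

We identify $N(X)$ with $B(X)$. In particular, $N(X\times X')=N(X)\otimes N(X')$ for flag products.

Let $\mathcal S_i$ be the tautological bundle of rank one $C_i$-modules on $(Y_i)_L$. Identifying $h_i$ with $c_{q_i^2}(\mathcal S_i^\vee)$, we get
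$$N(Y)=S/(h_1^{m_1},\dots,h_r^{m_r}).$$

**Lemma 7.** *Let $X=\operatorname{Fl}(k_1,\dots,k_s;V)$ belong to $A_i$, with all $k_j$ divisible by $q_i$. For each $j$, the class*
$$\prod_{b\ \mathrm{in\ block}\ j}(1+\xi_b+h_i)\in N(X\times Y_i)$$
*is rational.*

*Proof.* Let $\mathcal I$ be the tautological ideal on $Y_i$, and $\mathcal V_\bullet$ the tautological flag on $X$. The bundle $\mathcal Hom_{A_i}(\mathcal I,\mathcal V_j/\mathcal V_{j-1})$ is defined over $F$. Over $L$ it becomes $\mathcal Hom_{C_i}(\mathcal S_i,\mathcal E_j)$. We show that its total Chern class is the displayed product.

By Proposition 6 and the split case, pullback to $\tilde X=\operatorname{Fl}(q_i,\dots,q_i;V)$ is injective on $N$. On $\tilde X_L$, the bundle $\mathcal E_j$ is filtered with quotients rank one $C_i$-modules $\mathcal L_b$, and $c_{q_i^2}(\mathcal L_b)=\xi_b$.

The vector bundle $\mathcal Hom_{C_i}(\mathcal S_i,\mathcal L_b)$ has rank $q_i^2$. For degree reasons, its total Chern class in $N$ is $1+\gamma$, with
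$$\gamma\in N^{q_i^2}(\tilde X\times Y_i)=N^{q_i^2}(\tilde X)\oplus N^{q_i^2}(Y_i).$$
The bundle restricts to $\mathcal L_b$ on $\tilde X_L\times\{\mathrm{pt}\}$. By (2), it restricts to $\mathcal S_i^\vee$ on $\{\mathrm{pt}\}\times(Y_i)_L$. Hence $\gamma=\xi_b+h_i$, and the Whitney formula finishes the proof. ∎

## 6. Rational classes

**Proposition 8.** *The ring $\operatorname{Rat}(Y)$ is the image of $R\subset S$ in $N(Y)$.*

*Proof.* **Step 1: stabilization.** By periodicity of $\nu$, we may assume that all $a^{(j)}_i\ge0$. Choose an integer $\kappa$ larger than $\dim Y$, all $d_j$ and all $a_i^{(j)}$. Let $Y'$ be the product over $i$ of the varieties of submodules of reduced dimension $q_i$ in $A_i^{\oplus\kappa}$.

The first summands give an embedding $Y\subset Y'$. The submodules that project injectively to the first summand form an open subset of $Y'$. This subset is a vector bundle over $Y$, with zero section the given embedding. Hence $\operatorname{Ch}(Y')\to\operatorname{Ch}(Y)$ is surjective.

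We have $N(Y')=S/(h_i^{\kappa m_i})_i$, and restriction to $Y$ preserves each $h_i$. So it suffices to prove $\operatorname{Rat}^d(Y')=R^d$ for $d<\kappa$.

**Step 2: restriction to projective spaces.** Over $L$, define
$$\iota:P=\prod_i\mathbb P_L^{\kappa m_i-1}\to Y'_L,\qquad(\ell_i)\mapsto(\ell_i\otimes_LC_i).$$
Let $x_i$ be the hyperplane classes on $P$. Since $\iota^*\mathcal S_i=\mathcal O_i(-1)^{\oplus q_i^2}$, we have $\iota^*h_i=x_i^{q_i^2}$. Thus, in degrees less than $\kappa$, the map $\iota^*:N(Y')\to N(P)=\operatorname{Ch}(P)$ is the inclusion $S\subset\mathbb F_p[x]$.

Pullbacks to $P$ may be computed over $\bar L$. There $\iota^*T_i\cong\mathcal O_i(-1)^{\oplus q_i}$. So the generator in (F6) indexed by $(\lambda_i)$ pulls back to $w[\mathcal O(a)]$, where
$$a_i=|\lambda_i|,\qquad w=\operatorname{ind}(A^a)\prod_i\dim\Sigma^{\lambda_i}(\mathbb Q^{q_i}).\tag{3}$$

**Step 3: every rational class lies in $R$.** The determinant of the $\operatorname{GL}_{q_i}$-module $\Sigma^{\lambda_i}(\mathbb Q^{q_i})$ is a power of $\det$. Evaluating on scalar matrices gives
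$$q_i\ \big|\ |\lambda_i|\cdot\dim\Sigma^{\lambda_i}(\mathbb Q^{q_i}).$$
Therefore $\nu(a)\mid w$ in (3).

Let $Z\subset Y'$ be an integral closed subvariety of codimension $d<\kappa$. Then $\operatorname{ch}[\mathcal O_Z]$ is $[Z]$ plus terms of higher codimension. By (F6), its pullback to $P$ is the image of a sum $\sum n_a\exp(a\cdot x)$ with $\nu(a)\mid n_a$. The Chow ring of $P$ has no relations in degrees at most $d$. Lemma 5 therefore gives $\iota^*[Z]\in R^d$.

**Step 4: the generators of $R$ are rational.** Let $a=a^{(j)}$, and write $a_i=c_iq_i+b_i$ with $0\le b_i<q_i$. Choose $\lambda_i$ so that
$$\Sigma^{\lambda_i}T_i^\vee=(\det T_i^\vee)^{\otimes c_i}\otimes\Lambda^{b_i}T_i^\vee.$$
These partitions fit in the boxes, by the choice of $\kappa$.

The $p$-part of $\binom{q_i}{b_i}$ is $q_i/\gcd(q_i,b_i)$. So the $p$-part of $w$ in (3) is exactly $d_j$. By (F6), some element of $K_0(Y')$ pulls back to $w[\mathcal O(a)]$. Its $d_j$-th Chern class is rational and pulls back to $\binom w{d_j}y_j^{d_j}$. This binomial coefficient is prime to $p$, so $y_j^{d_j}$ is rational. ∎

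Each $h_i^{m_i}=x_i^{q_i\deg A_i}$ lies in $R$, since $\nu$ takes the value $q_i\operatorname{ind}_pA_i$ on the $i$-th unit vector. As $S$ is graded free over $R$, it follows that $N(Y)$ is graded free over $\operatorname{Rat}(Y)=R/(h_i^{m_i})_i$, and that
$$N(Y)\big/\big(\operatorname{Rat}^{>0}(Y)\big)=H.$$
Comparing top degrees, the top degree of $\operatorname{Rat}(Y)$ is $\dim Y-\delta$.

Choose a nonzero rational class $u$ of that degree. The functional $b\mapsto\deg(ub)$ on $N(Y)$ is nonzero, by the definition of $N$. It is supported in degree $\delta$. It factors through $H$, because $u\cdot\operatorname{Rat}^{>0}(Y)=0$. After rescaling $u$, we therefore have
$$u\in\operatorname{Rat}^{\dim Y-\delta}(Y),\qquad\deg(ub)=\tau(b)\quad\text{for all }b\in N(Y).\tag{4}$$

**Proposition 9.** *For every flag product $X$, the image of $\operatorname{Rat}(X\times Y)$ in $N(X)\otimes H$ is $\rho(N(X))$. Moreover,*
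$$\operatorname{pr}_{X*}\operatorname{Rat}(X\times Y)=\Theta(N(X)).$$

*Proof.* We may assume $N(X)\ne0$. Let $W$ be the image. It is a subring, and it contains $\rho(N(X))$ by Lemma 7. Pushforward to $Y$ preserves rationality, so
$$(\deg\otimes1)(W)\subset H^0.\tag{5}$$

Note that $\rho(b)\equiv b\otimes1$ modulo $N(X)\otimes H^{>0}$. If $W\ne\rho(N(X))$, then $W$ therefore contains a nonzero $z\in N(X)\otimes H^{>0}$. Let $z_c\in N(X)\otimes H^c$ be its nonzero component with $c$ minimal.

By nondegeneracy of the degree pairing, there is $b\in N(X)$ with $(\deg\otimes1)((b\otimes1)z_c)\ne0$. This element is the $H^c$-component of $(\deg\otimes1)(\rho(b)z)$. Since $c>0$, this contradicts (5). The first assertion follows.

Together with (4), it gives
$$\operatorname{pr}_{X*}\big(\operatorname{Rat}(X\times Y)\cdot(1\times u)\big)=\Theta(N(X)).\tag{6}$$
It remains to show that $\operatorname{pr}_{X*}g$ lies in this space for every $g\in\operatorname{Rat}(X\times Y)$.

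Choose $b\in N^\delta(Y)$ with $\deg(ub)=1$. Restriction to the generic fibre of the first projection, $\operatorname{Ch}(Y\times Y)\to\operatorname{Ch}(Y_L)$, is surjective. So $b$ is the restriction of some $\beta\in\operatorname{Rat}^\delta(Y\times Y)$.

The correspondence $\varepsilon=\beta\cdot(1\times u)$ has degree zero and multiplicity $\deg(bu)=1$. By the projection formula,
$$\operatorname{pr}_{X*}g=\operatorname{pr}_{X*}(\varepsilon\circ g)=\operatorname{pr}_{X*}\big((\beta\circ g)\cdot(1\times u)\big).$$
Since $\beta\circ g$ is rational, (6) applies. ∎

## 7. Proofs of Theorems 1 and 2

**Lemma 10.** *For a flag product $X$, the multiplicity of $U_q(j)$ in $M(X)$ is the dimension of $\operatorname{pr}_{X*}\operatorname{Rat}^{\dim Y+j}(X\times Y)\subset N^j(X)$.*

*Proof.* Consider the pairing
$$\operatorname{Hom}(M(Y)(j),M(X))\times\operatorname{Hom}(M(X),M(Y)(j))\to\mathbb F_p,\qquad(f,g)\mapsto\operatorname{mult}(g\circ f).$$
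We compute its rank in two ways.

The projector defining $U_q$ has multiplicity one. So replacing $M(Y)$ by $U_q$ does not change the rank. The ring $\operatorname{End}(U_q)$ is local, with maximal ideal $\ker(\operatorname{mult})$.

A complete decomposition of $M(X)$ splits the pairing orthogonally. An indecomposable summand contributes only if an automorphism of $U_q(j)$ factors through it, that is, only if it is isomorphic to $U_q(j)$. Each such summand contributes rank one. The rank is therefore the required multiplicity.

On the other hand, let $f_\eta\in\operatorname{Ch}_j(X_L)$ be the restriction of $f$ to the generic fibre over $Y$. Then
$$\operatorname{mult}(g\circ f)=\deg\big(f_\eta\cdot(\operatorname{pr}_{X*}g)_L\big).$$
Every element of $\operatorname{Ch}_j(X_L)$ is some $f_\eta$, and $g$ ranges over $\operatorname{Ch}^{\dim Y+j}(X\times Y)$. By the definition of $N$, the rank is the stated dimension. ∎

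**Proof of Theorem 1.** Lemma 4(3) lists the possible summands and shows that they are distinct. Lemma 10 and Propositions 6 and 9 give their multiplicities. ∎

**Proof of Theorem 2.** By Lemma 4(2) and (F3), we may take $X=Y$.

The class $u$ is represented by a $\delta$-dimensional cycle over $F$. By (4), the support of this cycle carries a zero-cycle of degree prime to $p$ over $L$. Hence $\operatorname{cdim}_pY\le\delta$.

Conversely, suppose a closed subvariety $Z\subset Y$ carries such a zero-cycle over $L$. Taking its closure and rescaling gives a correspondence $\alpha\in\operatorname{Ch}_{\dim Y}(Y\times Y)$ of multiplicity one, supported on $Y\times Z$.

By Proposition 9, the transpose of $\alpha$ has image $\rho(b)$ in $N(Y)\otimes H$ for some $b$. Its $H^0$-component shows that $b=[\mathrm{pt}]$. By (4), we get $\alpha_*u=\Theta([\mathrm{pt}])$ in $N(Y)$.

The same computation applies to the diagonal, so $\alpha_*u=u\ne0$. But $\alpha_*u$ is represented by a $\delta$-dimensional cycle supported on $Z$. Hence $\dim Z\ge\delta$. ∎

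## 8. Rigidity

**Proof of Theorem 3.** Use a superscript $E$ for data computed over $E$. Since $\nu^E(a)\mid\nu(a)$, every $E$-admissible tuple is $F$-admissible.

Suppose that $q$ is $F$-admissible and $\delta_q^E=\delta_q$. Then a minimal basis over $F$ is also minimal over $E$, with the same values $d_j$. Hence $R^E=R$, and Theorem 1 gives:

$(\dagger)$ The tuple $q$ is $E$-admissible, and $\mu^E_{q,j}=\mu_{q,j}$ for every flag product and every $j$.

(c)⇒(a). By $(\dagger)$, the complete decompositions of $M(X)$ and $M(X_E)$ have the same number of summands. By Rost nilpotence, no nonzero summand vanishes over $E$. So no summand decomposes further.

(a)⇒(b). We have $U(X)_E\cong U(X_E)$, and (F3) applies.

(b)⇒(c). Theorem 2 gives $\delta^E_{q'}=\delta_{q'}$ for every $E$-admissible $q'$. It remains to show that every $F$-admissible $q$ is $E$-admissible.

By Lemma 4, $U((Y_q)_E)\cong U^E_{q'}$ for some $E$-admissible $q'$. By $(\dagger)$ applied to $q'$, the unshifted motive $U_{q'}$ occurs in $M(Y_q)$. It must be the upper summand, so $q=q'$.

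Finally, (c) holds if all $\operatorname{ind}_pA^a$ are preserved. For $r=1$ we have $\nu(a)=q\operatorname{ind}_pA_1$ whenever $p\nmid a$. The admissible $q$ are then the divisors of $\operatorname{ind}_pA_1$, and
$$\delta_q=q(\operatorname{ind}_pA_1-q).\tag{7}$$
So (c) is equivalent to the preservation of $\operatorname{ind}_pA_1$. ∎

**Proof of Theorem A.** Theorem 3 gives the result with coefficients in $\mathbb F_p$, for every $p$. By [DC, Proposition 3.5], complete decompositions of projective homogeneous varieties of inner type remain complete when $\mathbb F_p$ is replaced by a finite field of characteristic $p$. Applying this over $F$ and over $E$ settles the case of finite fields.

For integral coefficients we use a lifting argument in the style of [PSZ, §2]. Let $M$ be a summand of the integral motive of $X$, and suppose $M_E=M_1\oplus M_2$ with both summands nonzero. We show that $M$ is decomposable.

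Put $\Omega=\operatorname{End}(M_{\bar E})\cong\prod_jM_{n_j}(\mathbb Z)$, and let $\Lambda\subset\Omega$ be the image of $\operatorname{End}(M)$. Let $c$ be the degree of a finite Galois splitting field of $A$. The Galois group fixes Schubert classes, so transfer gives $c\Omega\subset\Lambda$. Let $\pi\in\Omega$ be the projector of $M_1$. By Rost nilpotence, $\pi\ne0,1$.

Fix a prime $p\mid c$. By the mod $p$ result and Krull–Schmidt, $M\bmod p$ has a summand that becomes isomorphic to $M_1\bmod p$ over $E$. Its projector gives an idempotent of $\Lambda/p\Lambda$, which lifts to an idempotent $\pi_p\in\Lambda\otimes\mathbb Z_p$.

In each matrix factor, $\pi_p$ and $\pi$ have the same rank. Hence $\pi_p=g_p\pi g_p^{-1}$ for some $g_p\in\prod_j\operatorname{GL}_{n_j}(\mathbb Z_p)$. Multiplying by an element commuting with $\pi$, we may take $g_p\in\prod_j\operatorname{SL}_{n_j}(\mathbb Z_p)$.

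The maps $\operatorname{SL}_n(\mathbb Z)\to\operatorname{SL}_n(\mathbb Z/c)$ are surjective. So there is $g\in\prod_j\operatorname{SL}_{n_j}(\mathbb Z)$ congruent to $g_p$ modulo $c\mathbb Z_p$ for every $p\mid c$. Then $g\pi g^{-1}$ lies in $\Lambda\otimes\mathbb Z_p$ for every prime $p$, and hence in $\Lambda$.

This is a nontrivial idempotent. The kernel of $\operatorname{End}(M)\to\Lambda$ is a nil ideal, so the idempotent lifts to $\operatorname{End}(M)$. Thus $M$ is decomposable. ∎

The same proof applies to flag products for several algebras, whenever condition (c) of Theorem 3 holds at every prime.

## 9. Generalized Severi–Brauer varieties

We return to one algebra, and to the notation $U_l=U(\operatorname{SB}_{p^l}(A))$.

**Proof of Theorem B.** Take $r=1$ and $q=p^l$. By (7), $H=\mathbb F_p[h]/(h^{p^{n-l}})$, and $\tau$ extracts the coefficient of $h^{p^{n-l}-1}$.

The ring $B(\operatorname{SB}_k(A))$ is zero unless $q\mid k$. If $k=qf$, it is the Chow ring of $\operatorname{Gr}(f,\deg A/q)$, with degrees multiplied by $q^2$. It has the Schur basis
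$$s_I=\frac{\det(\xi_c^{\,a})_{a\in I,\ 1\le c\le f}}{\prod_{c<c'\le f}(\xi_{c'}-\xi_c)},\qquad\deg s_I=q^2\|I\|,$$
indexed by the $f$-element subsets $I\subset\{0,\dots,\deg A/q-1\}$.

The denominator is invariant under translation. The binomial theorem and the Cauchy–Binet formula therefore give the classical identity
$$\rho(s_I)=\sum_J\det\Big[\tbinom ab\Big]_{a\in I,\ b\in J}\ s_J\otimes h^{\|I\|-\|J\|}.$$
So the matrix in Theorem B is the matrix of $\Theta_q$, and Theorem 1 applies. ∎

For a division algebra $D$ of degree $p^n$, let $\mu_l(n,m;t)$ be the polynomial whose coefficient of $t^j$ is the multiplicity of $U_l(j)$ in $M(\operatorname{SB}_{p^m}(D))$. Theorem B shows that it is independent of $D$ and $F$, and that
$$\mu_l(n,m;t)=\mu_0\big(n-l,\ m-l;\ t^{p^{2l}}\big)\qquad(0\le l\le m\le n).\tag{8}$$
It also gives $\mu_m(n,m;t)=1$. The Poincaré polynomials of all the upper motives are thus determined recursively by
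$$P(U_m,t)=\binom{p^n}{p^m}_{\!t}-\sum_{l<m}\mu_l(n,m;t)\,P(U_l,t),$$
where the first term is the Gaussian binomial coefficient.

**Proof of Corollary C.** By (8), it suffices to decide when $\mu_0(n',m';t)\ne0$ for $0<m'<n'$.

If $p^{m'}>2$, then $U_0(2)$ occurs, by [Z, Corollary 3.8]. If $p^{m'}=2$, no shift of $U_0$ occurs, because the motive of $\operatorname{SB}_2$ of a $2$-primary division algebra is indecomposable [K13, Theorem 4.2].

Finally, type 0 means that no shift of $U_l$ with $1\le l<m$ occurs. This holds exactly when $m\le1$ or $p^m=4$. ∎

**Examples.** Zhykhovich [Z, §4] computed $\mu_0(2,1;t)=t^2+\dots+t^8$ for $p=3$, and $\mu_0(3,2;t)=t^2+\dots+t^7$ for $p=2$. Formula (8) gives the following.

- If $\deg D=27$, the shifts of $U_1$ in $M(\operatorname{SB}_9(D))$ are $U_1(18),U_1(27),\dots,U_1(72)$, each occurring once.
- If $\deg D=16$, the shifts of $U_1=M(\operatorname{SB}_2(D))$ in $M(\operatorname{SB}_8(D))$ are $U_1(8),U_1(12),\dots,U_1(28)$, each occurring once.
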